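# On Spectral Convergence of Extended Dynamic Mode Decomposition for Hyperbolic Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Korda and Mezić proved that the operator $\mathcal K_N$ computed by Extended Dynamic Mode Decomposition (EDMD) converges strongly to the Koopman operator. They also proved that a limit of its eigenvalues is a Koopman eigenvalue if the eigenfunctions have a nonzero weak limit. For a mixing measure-preserving system this proviso fails at every limit other than $1$, which leaves open what the computed eigenvalues mean. We answer this question for the leading eigenvalues of typical uniformly hyperbolic systems in any dimension. The algorithm is unregularized EDMD with a local dictionary, such as finite elements, splines or indicator functions. For almost every volume-preserving Anosov diffeomorphism of a torus, the eigenvalues of $\mathcal K_N$ outside a fixed disc of radius less than one converge to the Ruelle–Pollicott resonances. The convergence holds along the full sequence, with multiplicity, at a polynomial rate and without spurious eigenvalues. The same is true for almost every hyperbolic attractor once the lag between snapshots exceeds a constant. Polynomially many samples suffice, and in the volume-preserving case they may come from one trajectory. For mixing systems, the predicted correlations converge uniformly over an infinite horizon. An example shows that "almost every" cannot be replaced by "every".

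## 1 Introduction

Spectral analysis of the Koopman operator [20] is a standard way of extracting time scales and coherent structures from data. Many computations use EDMD [23], which fits the operator by least squares on $N$ observables using $M$ snapshots. As $M\to\infty$, the fitted operator $\mathcal K_{N,M}$ tends to a Galerkin approximation $\mathcal K_N$ [18]. Korda and Mezić [19] showed that $\mathcal K_N$ converges strongly as $N\to\infty$. They deduced convergence of finite-horizon predictions and a conditional form of spectral convergence along subsequences.

For chaotic dynamics these results do not explain the output of the algorithm. The $L_2$ spectrum of an invertible mixing system is the unit circle and its only eigenvalue is $1$, whereas EDMD returns eigenvalues inside the disc. Residual methods [6, 14] test such eigenvalues against a chosen function space. The natural candidates for their limits are the Ruelle–Pollicott resonances [21], which govern the decay of correlations.

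Convergence of EDMD to resonances is known for analytic expanding maps in dimension one [22, 24]. Approximation theorems for invertible hyperbolic maps use Fourier modes near a linear map [11], Markov partitions [12], or added smoothing [2, 7, 8]. Blank, Keller and Liverani [2] found that without smoothing the indicator dictionary produces spurious eigenvalues for linear toral automorphisms. They listed the unsmoothed scheme among their open questions.

We show that near the unit circle this failure is exceptional. The main result is Theorem 3. For almost every system and any prescribed local dictionary, the spectrum of $\mathcal K_N$ outside a fixed disc converges to the resonances. Volume-preserving systems are treated with any lag, including lag one. Dissipative systems are treated with a sufficiently large fixed lag. The disc depends on hyperbolicity and dictionary constants, but not on the rate of mixing.

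The proof has two main steps.

1. A typical smooth map has small fluctuations at scales much larger than the mesh. An orbit rarely meets the same fluctuation twice, so they act like independent noise. We turn this into an operator-norm estimate for projections whose kernel is nearly dominated by a probability kernel. This step borrows from the replica method for random walks in random environments [3] and from moment methods for sparse matrices [4].
2. At lag one the least-squares projection is not dominated closely enough. We deform it analytically into a convolution and prove an energy estimate along the deformation. The two-constants theorem then carries the first estimate back to EDMD. The energy estimate is of Kato-smoothing type [16]. The division into damped and rarely damped contributions is in the spirit of [10].

Stability of resonances under independent noise is taken from [13, 17].

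Section 2 fixes the setting and Section 3 introduces an averaged operator. Sections 4 and 5 carry out the two steps. Section 6 proves spectral convergence and gives two examples. Section 7 treats finite data, Section 8 treats predictions, and Section 9 concludes.

### Notation

We write $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, $d\ge2$, and $\langle f,g\rangle=\int_{\mathcal M}f\bar g\,dx$. The symbols $\|\cdot\|_\infty$ and $\|\cdot\|_2$ denote the supremum and $L_2$ norms and the corresponding operator norms. A constant is *structural* if it depends only on the numbers $d,r,L,\kappa,D$ introduced below. Other constants $C$ may depend on the system, the lag and the order of a moment, but never on the resolution $h$. All estimates are for sufficiently small $h$.

## 2 Extended Dynamic Mode Decomposition

Let $x^+=T(x)$ be a system on a compact set $\mathcal M\subset\mathbb T^d$, with Koopman operator $\mathcal Kf=f\circ T$. Bounded regions of $\mathbb R^d$ are included by rescaling. The data are pairs $(x_i,T^\tau x_i)$, $i\le M$, where the integer $\tau\ge1$ is the lag. For an $N$-dimensional space $\mathcal F_N$ of observables, EDMD sets
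$$\mathcal K_{N,M}\phi=\operatorname*{arg\,min}_{f\in\mathcal F_N}\sum_{i=1}^M|f(x_i)-\phi(T^\tau x_i)|^2,\qquad \phi\in\mathcal F_N .$$
If the $x_i$ are sampled from a measure $\mu$, the limit as $M\to\infty$ is
$$\mathcal K_N=P\mathcal K^\tau|_{\mathcal F_N},$$
where $P$ is the $L_2(\mu)$-orthogonal projection onto $\mathcal F_N$.

The maps $T$ will be small perturbations of an arbitrary map $T_0$ of the following kind.

**Assumption 1 (hyperbolicity).** The map $T_0$ is a $C^r$ embedding of a neighborhood of $\mathcal M$, for an integer $r\ge4$, and $T_0\mathcal M\subset\operatorname{int}\mathcal M$. On $\Lambda=\bigcap_jT_0^j\mathcal M$ we have $\|DT_0^{\pm1}\|<L$, and there is a continuous invariant splitting $E^u\oplus E^s$ with $E^u\ne0$. This splitting is orthogonal for a continuous Riemannian norm within a factor $L$ of the Euclidean norm. In that norm, $DT_0$ expands $E^u$ and contracts $E^s$ by more than $\kappa>1$.

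We take $\mathcal M$ to be a sufficiently small trapping neighborhood of $\Lambda$. For an Anosov map, $\mathcal M=\mathbb T^d$.

The dictionaries are indexed by a resolution $h=1/n$, $n\in\mathbb N$, so that $N=N(h)$. Let $J$ be the periodization of the probability density
$$c_d\,h^{-d}\big(1+|x|^2/h^2\big)^{-(d+2)/2}.$$
We also write $J$ for convolution with this density.

**Assumption 2 (locality).** The measure $\mu$ has a density between $1/D$ and $D$ on $\mathcal M$. The space $\mathcal F_N$ contains the constants, and $Pf(x)=\int_{\mathcal M}P(x,y)f(y)\,dy$ with $|P(x,y)|\le DJ(x-y)$.

This holds for piecewise polynomials of fixed degree, continuous or not, on quasi-uniform meshes of a polyhedral $\mathcal M$. It also holds for splines on uniform grids. Indeed, these spaces have stable local bases, so the inverse Gram matrix decays exponentially off the diagonal [9]. No smoothness of the sampling density is required.

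The next assumption is used only for short lags and for trajectory data.

**Assumption 3 (volume preservation).** We have $\mathcal M=\mathbb T^d$, the measure $\mu$ is Lebesgue measure, and $T_0$ preserves it. Moreover $\mathcal F_N\subset H^{1/3}$, and
$$\|f\|_{H^{1/3}}\le Dh^{-1/6}\|f\|_{H^{1/6}}\qquad\text{for } f\in\mathcal F_N .$$

The last condition is the usual inverse inequality. Its exponents are below $1/2$, so it holds for all the dictionaries above, including indicator functions.

### 2.1 Almost every system

Following the idea of prevalence [15], we define "almost every" through a random smooth perturbation. Fix smooth divergence-free fields $V_1,\dots,V_d$ supported in $(-1,1)^d$, with $V_i$ equal to the $i$-th unit vector on $[-3/4,3/4]^d$. Let $\theta_{k,B}\in\mathbb R^d$ be independent vectors with a common smooth, compactly supported density. Set
$$v_k(x)=a_k\sum_{B\in(\mathbb Z/2^k\mathbb Z)^d}\ \sum_{i=1}^d\theta^i_{k,B}\,V_i(2^kx-B),\qquad a_k=\varepsilon\,2^{-k(r+1)} .$$
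The time-one map $\Phi_k$ of $v_k$ preserves volume and is $O(\varepsilon2^{-k})$-close to the identity in $C^r$. For small $\varepsilon>0$, the limit
$$T=\lim_{k\to\infty}\Phi_k\circ\cdots\circ\Phi_1\circ T_0$$
therefore exists in $C^r$ and lies in any prescribed neighborhood $\mathcal V$ of $T_0$.

A property holds for *almost every* $T$ if it has probability one for every $T_0$ and every sufficiently small $\varepsilon>0$. Such a property is $C^r$-dense, also within the volume-preserving class. The dictionaries are fixed in advance. The map $T$ is drawn once, and EDMD is applied to the same deterministic system at every resolution.

### 2.2 Resonances

Let $\mathcal L_T$ be the transfer operator, defined by $\langle f\circ T,g\rangle=\langle f,\mathcal L_Tg\rangle$. We use the following results of Gouëzel and Liverani [13, Sections 2, 4 and 7], together with the perturbation theorem of [17].

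If $\mathcal M$ and $\mathcal V$ are small enough, there are Banach spaces of distributions $\mathcal B\subset\mathcal B_w\subset(C^2)^*$, namely $\mathcal B^{1,1}$ and $\mathcal B^{0,2}$ in [13]. Smooth functions supported in $\mathcal M$ are dense in them, and $\|g\|_{\mathcal B}\le C\|g\|_{C^1}$. For $T\in\mathcal V$ the following hold.

**(S1)** On $\mathcal B$, the operator $\mathcal L_T$ has spectral radius $1$ and essential spectral radius at most $1/\kappa$.

**(S2)** Suppose $\varrho\in(1/\kappa,1)$ is not the modulus of an eigenvalue of $\mathcal L_T$. Let $\mathcal L$ be an average of transfer operators of maps within a small $C^4$-distance $\Delta$ of $T$. Then:

- $\mathcal L$ and $\mathcal L_T$ have equally many eigenvalues of modulus greater than $\varrho$, and these differ by $O(\Delta^\alpha)$ for some $\alpha>0$;
- on the complementary spectral subspace, $\|\mathcal L^j\|\le C\varrho^j$;
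- the resolvents, as maps $\mathcal B\to\mathcal B_w$, differ by $O(\Delta^\alpha)$ on compact subsets of $\{|z|\ge\varrho\}$ containing no eigenvalue of $\mathcal L_T$.

These results are written in [13] for Anosov maps. The estimates there concern one small stable leaf at a time and those parts of its preimages that meet the support of the density. They therefore apply to densities supported in a small trapping neighborhood of an attractor. See also [1, Theorem 1.2] and the discussion of stability following it.

The eigenvalues of $\mathcal L_T$ of modulus greater than $1/\kappa$ are the *resonances* of $T$. Eigenvalues are always counted with algebraic multiplicity. For $f,g\in C^\infty(\mathbb T^d)$ with $g$ supported in $\mathcal M$, the series
$$R_{f,g}(z)=\sum_{j\ge0}z^{-j-1}\langle f\circ T^{\tau j},g\rangle$$
extends meromorphically to $|z|>\kappa^{-\tau}$. Its poles are $\tau$-th powers of resonances.

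## 3 The averaged operator

Given $h$, let $k$ be the largest level with $a_k\ge\sqrt h$. Write
$$a=a_k\asymp h^{1/2},\qquad \ell=2^{-k}\asymp h^{1/(2r+2)},\qquad\theta_B=\theta_{k,B}.$$
In Sections 3–5 all other levels are frozen. The symbol $E$ denotes expectation over $\theta=(\theta_B)$, and $E_pZ=(E|Z|^p)^{1/p}$. Define
$$\bar{\mathcal K}=E\mathcal K,\qquad S=\bar{\mathcal K}^\tau,\qquad m=\Big\lceil\frac{(d+8)\log(1/h)}{\tau\log\kappa}\Big\rceil .$$
The operator $S$ appears only in the proof and is not part of the algorithm.

Fix $\varrho\in(\kappa^{-1},\kappa^{-1/2})$ that is not the modulus of a resonance of $T_0$. Shrink $\mathcal V$ so that (S2) at $T_0$ applies to all averages over $\mathcal V$. Every $T\in\mathcal V$ then has the same number $q$ of resonances $\lambda$ with $|\lambda|>\varrho$. Let $\chi(z)=\prod(z-\lambda^\tau)$, the product being over these resonances.

**Lemma 1.** *The following hold, (i) and (ii) uniformly in the frozen levels.*

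*(i) $\|Sf\|_{C^1}\le Ca^{-1}\|f\|_\infty$.*

*(ii) $S$ has exactly $q$ eigenvalues of modulus greater than $\varrho^\tau$. If $\chi_h$ is the monic polynomial with these roots, then $\|S^m\chi_h(S)\|_\infty\le h$. Moreover, $S^m$ is within $h$ of an operator of rank at most $q$.*

*(iii) For each $T$ there is $\alpha>0$ such that $\chi_h=\chi+O(h^\alpha)$ coefficientwise, and*
$$\langle(z-S)^{-1}f,g\rangle=R_{f,g}(z)+O(h^\alpha)$$
*on compact subsets of $\{|z|\ge\varrho^\tau,\ \chi(z)\neq0\}$.*

**Proof.** Write $T=T_+\circ\Phi_k\circ T_-$, where $T_\pm$ are frozen. Given $y$, choose $B$ with $|y/\ell-B|_\infty\le1/2$. The map $\theta_B\mapsto(\Phi_k(y)-y)/a$ has derivative $I+O(a/\ell)$, and its higher derivatives in $(\theta_B,y/a)$ are bounded. Hence $\bar{\mathcal K}$ has a kernel $\mathsf k(x,y)$ supported in $|y-T_-x|\le Ca$, whose derivatives of order $i\le3$ are $O(a^{-d-i})$. This gives (i).

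Let $\bar{\mathcal L}=E\mathcal L_T$. The map $f\mapsto\bar{\mathcal K}f$ sends bounded functions into $\mathcal B^*$ with norm $O(a^{-2})$. The map $u\mapsto(x\mapsto u(\mathsf k(x,\cdot)))$ goes in the opposite direction with norm $O(a^{-d-1})$. These maps intertwine $\bar{\mathcal K}$ and $\bar{\mathcal L}^*$, and their two compositions are the squares of these operators. The nonzero isolated eigenvalues of the two operators therefore agree, with multiplicity.

By (S2) at $T_0$, the part of $S^m$ complementary to the $q$ leading eigenvalues has norm at most $Ca^{-d-3}\varrho^{\tau m}\le Ch^2$. The polynomial $\chi_h(S)$ annihilates the leading part, which proves (ii).

Finally, all maps in the average are within $C\ell$ of $T_-$ in $C^r$, and hence within $C\ell$ of $T$. Statement (iii) follows from (S2) at $T$, after expanding $(z-w^\tau)^{-1}$ in partial fractions in $w$. $\square$

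## 4 EDMD as a random walk

In this section $Q$ is any integral operator on $\mathcal M$ satisfying
$$Q1=1,\qquad |Q(x,y)|\le e^{\delta\tau}J(x-y),\tag{1}$$
and $A=Q\mathcal K^\tau$. The structural number $\delta\in(0,1)$ is chosen below. We compare $A$ with $S$. All estimates are uniform in $Q$ and in the frozen levels.

### 4.1 Preliminaries

A *walk* is a sequence $X_{j+1}=F_j(X_j)+\omega_{j+1}$, where the $F_j\in\mathcal V$ are fixed maps and the $\omega_j$ are independent. If $\tau$ divides $j$, then $\omega_j$ has density $J$ conditioned on $|\omega_j|\le\sqrt h$. Otherwise $\omega_j=0$. The start $X_0$ is either a given point of $\mathcal M$ or uniformly distributed in $\mathcal M$.

**Lemma 2.** *Let $\sigma>0$ be small and $u\ge s+m\tau$. Conditionally on $X_0,\dots,X_s$, each of the events*
$$|X_u-y|\le\sigma\quad(y\text{ fixed}),\qquad |X_u-X_{u'}|\le\sigma\quad(u'<u)$$
*has probability at most $C\sigma$. For a uniform start, the same bounds hold unconditionally for all $u\ge0$.*

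**Proof.** Extend the splitting and the adapted norm continuously to a neighborhood of $\mathcal M$. A narrow cone field around $E^u$ is preserved and expanded by more than $\kappa$ under all maps $F+\omega$, with $F\in\mathcal V$ and $\omega$ small.

Let $s'$ be the first multiple of $\tau$ after $s$, and condition on all noises except $\omega_{s'}$. The law of $X_{s'}$ is dominated by a combination, of bounded total weight, of uniform laws on balls of radius $h$. Slice such a ball into flat discs parallel to $E^u$ at its center. It suffices to estimate the proportion of each disc on which the event occurs.

Enlarge the disc by a constant factor and consider its image at time $u$. By the standard graph-transform estimates there is $\delta_0>0$ such that every intrinsic $\delta_0$-ball in this image, away from the boundary, has three properties:

- it is a graph tangent to the cone;
- its chords contract by $\kappa$ in the adapted norm at each backward step;
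- the Jacobian of the map from the disc varies on it by at most a constant factor.

The last property holds because the maps are uniformly $C^2$, and distances between corresponding points and tangent planes decay geometrically backwards in time. Since $\kappa^{u-s'}\ge1/h$, the preimage of such a ball has diameter $O(h)$.

Suppose the event occurs at two points of the same ball, and let $\Delta_j$ be the difference of their trajectories at time $j$. If the target is a fixed point, which includes the case $u'<s'$, then $|\Delta_u|\le2\sigma$. Otherwise $|\Delta_u-\Delta_{u'}|\le2\sigma$, while $\Delta_u$ is at least $\kappa$ times longer than $\Delta_{u'}$ in the adapted norms at $X_u$ and $X_{u'}$. These two points are $\sigma$-close, so the two norms differ by less than a factor $\sqrt\kappa$. In both cases $|\Delta_u|\le C\sigma$.

Choose a maximal $\delta_0$-separated subset of the image of the event. The balls of radius $\delta_0$ around its points cover that image, and those of radius $\delta_0/2$ are disjoint. By bounded distortion, the part of the event belonging to each larger ball has measure at most $C\sigma$ times that of the preimage of the smaller ball. Summing gives the proportion $C\sigma$.

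For a uniform start, apply the same argument at time $0$ to balls of radius $\delta_0$. $\square$

From now on $\sigma=\sqrt\ell\asymp h^\beta$, where $\beta=1/(4r+4)$. Consider a fixed number of independent walks $X^i$, each of length $O(m)$, and mark $\nu\ge1$ of the pairs $(i,u)$. We require one of the following:

- in each walk the marked times are at least $m\tau$ and are at least $m\tau$ apart; or
- the starts are uniform and each walk has one mark, at an arbitrary time.

A mark $(i,u)$ is *isolated* if $|X^i_u-X^{i'}_{u'}|>\sigma$ for all $(i',u')\ne(i,u)$.

**Lemma 3.** *There is a structural $\gamma\in(0,1/10)$ such that the probability that no mark is isolated is at most $Ch^{\gamma\nu}$.*

**Proof.** The *window* $(i,w)$ is the part of walk $i$ with times in $[wm\tau,(w+1)m\tau)$. There are boundedly many windows. A window is *hit* if it contains a time $u$ such that $|X_u^i-X_{u'}^{i'}|\le\sigma$ for some $(i',u')\neq(i,u)$ with $u'\le u$. For fixed starts we count only windows with $w\ge1$. A mark that is not isolated lies within $\sigma$ of a position in a hit window, as one sees by taking the later of the two times involved.

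First suppose that at least $H$ windows are hit, and choose a witness $(i',u')$ for each. Among them we can find $H/4$ windows with the same parity of $w$, and with either $i'\le i$ for all of them or $i'\ge i$ for all of them. Fix such a family, say with $i'\le i$.

Reveal the walks on the time intervals $((w-1)m\tau,(w+1)m\tau]$, for $w$ of that parity. Do so in increasing order of $w$, and for each $w$ in increasing order of $i$. Each prescribed hit is decided when its own piece is revealed. By Lemma 2, its conditional probability is at most $Cm^2\sigma\le\sigma^{1/2}$. This case therefore has probability at most $C\sigma^{H/8}$.

Next suppose that fewer than $H$ windows are hit. The maps are fixed and the noises have size at most $\sqrt h$. Thus a position known to accuracy $\sqrt h$ determines the next $\log(1/h)/(5\log L)$ positions to accuracy $h^{1/4}\le\sigma$. Consequently each window has a deterministic list of at most $h^{-C_1}$ sequences, one of which approximates the walk there within $\sigma$. Here $C_1\ge1$ is structural.

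Fix the hit windows and one sequence from each of their lists. If no mark is isolated, every mark lies within $2\sigma$ of a fixed set of $O(m)$ points. Applying Lemma 2 successively to the marks bounds the probability of this by $\sigma^{\nu/2}$. The second case therefore has probability at most $Ch^{-C_1(H-1)}\sigma^{\nu/2}$.

Taking $H=\lceil\beta\nu/(4C_1)\rceil$ proves the lemma with $\gamma=\beta^2/(32C_1)$. $\square$

### 4.2 Comparison with the averaged operator

Let $\tilde Q$ have the kernel of $Q$ restricted to $|x-y|\le\sqrt h$. Put $\tilde A=\tilde Q\mathcal K^\tau$ and $\tilde S=\tilde QS$. By (1) and Lemma 1(i),
$$\|\tilde A-A\|_\infty+\|\tilde S-S\|_\infty\le C\sqrt h.\tag{2}$$

A *word* is a product $G$ of $O(m)$ letters $\tilde A$, $\tilde S$ and $\tilde A-\tilde S$. Letters of the last kind are *marked*, and their number will be bounded. A word is *admissible* if every marked letter has at least $m$ unmarked letters immediately to its left. Removing the initial factor $\tilde Q$, we write $G=\tilde QG'$.

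**Lemma 4.** *Let $G$ have $n$ letters, of which $j\ge1$ are marked. Let $f,g$ be bounded and independent of $\theta$, and let $p$ be even. If $G$ is admissible, then for every $x\in\mathcal M$,*
$$E_p\,G'f(x)\le Ce^{\delta\tau n}h^{\gamma j}\|f\|_\infty .$$
*If $j=1$, then, whether or not $G$ is admissible,*
$$E_p\langle Gf,g\rangle\le Ce^{\delta\tau n}h^{\gamma}\|f\|_\infty\|g\|_\infty .$$

**Proof.** We have
$$\mathcal K^\tau-\bar{\mathcal K}^\tau=\sum_{i<\tau}\mathcal K^i(\mathcal K-\bar{\mathcal K})\bar{\mathcal K}^{\tau-1-i}.$$
So we may assume that each marked letter contains a single factor $\mathcal K-\bar{\mathcal K}$.

Read the word from left to right as a walk starting at $x$, according to the following rules.

- A factor $\mathcal K$ applies the map with parameters $\theta$.
- A factor $\bar{\mathcal K}$ applies the map with an independent copy of $\theta$, used only at that step.
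- A factor $\mathcal K-\bar{\mathcal K}$ is a sum over two choices: $\theta$ with sign $+$, or a private copy with sign $-$.
- A factor $\tilde Q$ adds the noise $\omega$ and multiplies by the ratio of its kernel to the noise density. This ratio has modulus at most $e^{\delta\tau}$.

Thus $E|G'f(x)|^p$ is a signed sum over the choices at $pj$ marks. Each term is an expectation involving $p$ walks that share $\theta$ and have independent noises and copies. Apart from its sign, the integrand depends only on the paths and the noises. It is bounded by $e^{\delta\tau np}\|f\|_\infty^p$.

The value of $T$ at $X$ involves only those $\theta_B$ with $|T_-X-\ell B|_\infty<2\ell$. Since $T_-$ is uniformly bi-Lipschitz and $\sigma\gg\ell$, positions more than $\sigma$ apart involve disjoint sets of indices.

Consider a configuration with an isolated mark, and take the first such mark in a fixed order. Reverse the choice at this mark. For every index $B$ involved at its position, exchange $\theta_B$ with the corresponding coordinate of the private copy. The marked step then uses the same parameter values as before, and no other step uses the exchanged coordinates. All paths are therefore unchanged.

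This operation is an involution that reverses the sign. It preserves the measure, because on each of finitely many invariant pieces it permutes independent, identically distributed coordinates. Hence the configurations with an isolated mark cancel exactly.

For the remaining configurations, condition on $\theta$, the copies and the choices. The walks are then independent, and Lemma 3 with $\nu=pj$ gives the first bound. For the second, write $\langle Gf,g\rangle=\langle G'f,\tilde Q^*g\rangle$ and use uniform starts. $\square$

We now fix
$$b=\lceil(2d+1)/\gamma\rceil+1,\qquad t=2bm .$$
For small $h$ we have $\tau t\le C_2\log(1/h)$ with a structural $C_2\geq 1$. Set $\delta=\gamma/(1000C_2)$, so that
$$e^{10\delta\tau t}\le h^{-\gamma/100}.\tag{3}$$

**Theorem 1.** *Let Assumption 1 and (1) hold, and let $p<\infty$. For $j\le4t$, $X\in\{A,S\}$ and $f,g$ independent of $\theta$,*
$$E_p\|X^t(A^j-S^j)X^t\|_\infty\le h^{\gamma/2},\qquad E_p\langle(A^j-S^j)f,g\rangle\le h^{\gamma/2}\|f\|_\infty\|g\|_\infty .$$

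**Proof.** We may take $p$ even and large. By (2) and (3), replacing $A,S$ by $\tilde A,\tilde S$ costs $O(h^{1/3})$. We make this replacement and drop the tildes on $A$ and $S$.

The identity
$$A^j-S^j=\sum_{i<j}A^i(A-S)S^{j-1-i}\tag{4}$$
and Lemma 4 give the second estimate. For the first we need two bounds on an admissible word $G$ of length at most $6t$.

*(a) If $G$ has one mark, then $E_p\|GS^m\|_\infty\le h^{3\gamma/4}$.* Jensen's inequality gives $\|Gf\|_\infty^p\le Ch^{-d}\int|G'f|^p$. By Lemma 1(ii), (2) and (3), the image of the unit ball under $S^m$ is covered by at most $h^{-q}$ balls of radius $Ch^{1/3}$. Their centers are bounded and independent of $\theta$. Applying Lemma 4 to the centers yields
$$E_p\|GS^m\|_\infty\le Ch^{\gamma-\gamma/100-(d+q)/p}+Ch^{1/3-\gamma/100}.$$
This proves (a) for large $p$.

*(b) If $G$ has $b-1$ marks, then $E_p\|G\tilde Q\|_\infty\le h^{1/2}$.* Indeed,
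$$\|G\tilde Q\|_\infty\le Ch^{-d}\iint\big|G'[\tilde Q(\cdot,y)](x)\big|\,dx\,dy ,$$
and $\|\tilde Q(\cdot,y)\|_\infty\le Ch^{-d}$. Now use Minkowski's inequality, Lemma 4 and $\gamma(b-1)\ge2d+1$.

For $X=S$ the theorem follows from (4) and (a).

For $X=A$, put $W=A^m(A^m-S^m)$, so that $A^{2m}=W+A^mS^m$. Then
$$A^t=W^b+\sum_{i<b}W^iA^mS^mA^{2m(b-1-i)} .$$
Substitute this for the last factor of $A^t(A^j-S^j)A^t$.

By (4), $W^{b-1}$ is a sum of $m^{b-1}$ admissible words with $b-1$ marks, and the next factor $W$ begins with $\tilde Q$. So (b) controls the term with $W^b$.

In each of the other terms, expand $W^i$ into $2^i$ unmarked words and apply (4) to $A^j-S^j$. Every resulting product starts with $GS^m$, where $G$ is admissible with one mark, so (a) applies.

The remaining factors cost at most $Ch^{-\gamma/100}$, and the number of products is polynomial in $\log(1/h)$. $\square$

Let $\tau_0=\max\{1,\lceil\delta^{-1}\log D\rceil\}$. For $\tau\ge\tau_0$, the EDMD projection $Q=P$ satisfies (1), so Theorem 1 applies to it.

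## 5 Volume-preserving systems

We now remove the restriction on the lag. Throughout this section Assumptions 1–3 hold and $\tau<\tau_0$. Then $U=\mathcal K^\tau$ is unitary and $S$ is a contraction on $L_2$. Put $s=1/6$ and
$$[f]=h^s\|f\|_{H^s},\qquad[f]'=h^{2s}\|f\|_{H^{2s}} ,$$
with the Sobolev norms defined by Fourier series. We have $[f]^2\le\|f\|_2[f]'$. The operators $U^{\pm1}$ have structurally bounded norms for both $[\cdot]$ and $[\cdot]'$.

### 5.1 An energy estimate

The first lemma says that every high frequency grows in the future or in the past.

**Lemma 5.** *There is a structural integer $R$ such that*
$$[f]^2\le\tfrac18\big([U^Rf]^2+[U^{-R}f]^2\big)+Ch^{2s}\|f\|_2^2 .$$

**Proof.** Since $T$ preserves volume, the squared Gagliardo seminorm of $U^{-i}f$ is
$$\mathcal G_i(f)=\iint\frac{|f(x)-f(y)|^2}{\operatorname{dist}(T^{\tau i}x,T^{\tau i}y)^{d+2s}}\,dx\,dy .$$
Take smooth functions with $\sum_l\varphi_l^2=1$. For $i\in\{0,\pm R\}$, each of $\mathcal G_i(f)$ and $\sum_l\mathcal G_i(\varphi_lf)$ is at most twice the other plus $C\|f\|_2^2$.

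Choose the supports so small that, near the support of $\varphi_l$, the distance in the denominator is within a factor two of $|B_i(x-y)|$. Here $B_i=DT^{\tau i}(x_l)$ for a point $x_l$ of the support. Since $|\det B_i|=1$, Plancherel's theorem shows that $\mathcal G_i(\varphi_lf)$ is comparable to
$$\int_{\mathbb R^d}|B_i^{-\top}\xi|^{2s}\,|\widehat{\varphi_lf}(\xi)|^2\,d\xi .$$
The factors in this comparison are structural, and the additive error is $C\|\varphi_lf\|_2^2$.

Evaluating $\xi$ on stable and unstable vectors gives
$$|\xi|\le C_3\kappa^{-\tau R}\max\big(|B_R^{-\top}\xi|,|B_{-R}^{-\top}\xi|\big)$$
with $C_3$ structural. Take $R$ large and sum over $l$. $\square$

For complex $\zeta$ define $Q_\zeta=(1-\zeta)J+\zeta P$.

**Lemma 6.** *There is a structural $\eta>0$ such that $\|(Q_\zeta U)^n\|_2\le C$ whenever $\operatorname{dist}(\zeta,[0,1])\le\eta$ and $n\le h^{-s}$.*

**Proof.** All constants $C$ in this proof are structural. Both $Q=J$ and $Q=P$ satisfy $0\le Q\le I$. For $J$ this holds because its kernel is a mixture of Gaussians. Both also satisfy
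$$\|(I-Q)f\|_2^2\le\langle(I-Q)f,f\rangle\le C[f]^2,\tag{5}$$
$$[Qf]\le C\|f\|_2,\qquad[Qf]+[Qf]'\le C[f].\tag{6}$$

To prove (5), note that $Q1=1$ and $|Q(x,y)|\le Ch^{2s}|x-y|^{-d-2s}$. For $J$, the middle term of (5) equals $\frac12\iint J(x-y)|f(x)-f(y)|^2$. For $P$ it equals $\|f-Pf\|_2^2$, and the Cauchy–Schwarz inequality applies.

For $J$, (6) follows from the decay of its Fourier transform. For $P$, Assumption 3 gives $[Pf]'\le D[Pf]$, and hence $[Pf]\le D\|f\|_2$. Splitting $Pf$ at the frequency where the weight defining $[\cdot]$ equals $2D$ gives
$$[Pf]\le[f]+2D\|f-Pf\|_2+\tfrac12[Pf].$$
Together with (5), this proves (6).

Choose $c\in[0,1]$ with $|\zeta-c|\le\eta$, and let $u_j=(Q_\zeta U)^ju_0$. Define
$$e_j^2=\langle(I-Q_c)Uu_j,Uu_j\rangle,\qquad r_j=Uu_j-u_{j+1},$$
$$\mathcal E=\sum_{j=1}^{n-1}e_j^2,\qquad\Sigma=\sum_{j=1}^n[u_j]^2,\qquad V=\max_{j\le n}\|u_j\|_2 .$$

By (5), $\|(P-J)w\|_2\le C[w]$ and $|\langle(P-J)w,Q_cw\rangle|\le C[w]^2$. Since $Q_c^2\le Q_c$, it follows that
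$$\|u_{j+1}\|_2^2\le\|u_j\|_2^2-e_j^2+C\eta[u_j]^2 .$$
Summing over $j$ gives
$$\|u_n\|_2^2\le\|u_1\|_2^2-\mathcal E+C\eta\Sigma.\tag{7}$$

It remains to bound $\Sigma$ by the dissipated energy $\mathcal E$. For $j\ge2$, (5) and (6) give
$$\|r_j\|_2\le e_j+C\eta[u_j],\qquad[r_j]'\le C([u_{j-1}]+[u_j]).$$
Therefore
$$\sum_{j=2}^{n-1}[r_j]^2\le C\big(\sqrt{\mathcal E\Sigma}+\eta\Sigma\big).$$

The differences $U^{\pm R}u_j-u_{j\pm R}$ are sums of $R$ terms of the form $U^lr_i$, with $|l|\le R$ and $j-R\le i<j+R$. For $R+2\le j\le n-R$, Lemma 5 therefore gives
$$[u_j]^2\le\tfrac14\big([u_{j+R}]^2+[u_{j-R}]^2\big)+C\sum_{i=j-R}^{j+R-1}[r_i]^2+h^sV^2 .$$
Here the constant in the last term of Lemma 5 has been absorbed by taking $h$ small. Each of the at most $2R+1$ remaining terms of $\Sigma$ is at most $CV^2$, by (6). Summing,
$$\Sigma\le\tfrac12\Sigma+C\sqrt{\mathcal E\Sigma}+C\eta\Sigma+CV^2 .$$

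For small $\eta$ we obtain $\Sigma\le C(\mathcal E+V^2)$. After decreasing $\eta$ again, (7) gives $\|u_n\|_2^2\le\|u_1\|_2^2+V^2/2$. The same inequality holds at all earlier positive times, so $V\le C\|u_0\|_2$. $\square$

### 5.2 Comparison at short lags

**Theorem 2.** *Let $A=P\mathcal K^\tau$. There is a structural $\gamma_1\in(0,\gamma/6]$ such that the estimates of Theorem 1 hold with $h^{\gamma_1}$ in place of $h^{\gamma/2}$, and with the $L_2$ operator norm in the first estimate.*

**Proof.** Replace $A$ by $Q_\zeta U$ in $X^t(A^j-S^j)X^t$, and call the result $G(\zeta)$. This is a polynomial in $\zeta$, so $\log E_p\|G(\zeta)\|_2$ is subharmonic. By Lemma 6 it is bounded above by a constant on the $\eta$-neighborhood $\Omega$ of $[0,1]$.

For $\zeta$ in the interval $I_0=[0,\delta/D]$, the operator $Q_\zeta$ satisfies (1). Theorem 1 therefore bounds $G(\zeta)$ in the supremum norm. Since all maps preserve volume, (3) bounds its $L_1$ operator norm by $2h^{-\gamma/100}$. The Riesz–Thorin theorem gives $E_p\|G(\zeta)\|_2\le h^{\gamma/5}$ on $I_0$.

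Let $c_*>0$ be the harmonic measure of $I_0$ in $\Omega\setminus I_0$, seen from $\zeta=1$. It is structural. The two-constants theorem yields
$$E_p\|G(1)\|_2\le Ch^{c_*\gamma/5}.$$
The same argument applies to the polynomial $\langle((Q_\zeta U)^j-S^j)f,g\rangle$. Take $\gamma_1=c_*\gamma/6$. $\square$

## 6 Convergence of the spectrum of $\mathcal K_N$

We can now prove the main result. Define the structural radius
$$\rho=\max\big\{\kappa^{-1/2},\ e^{-\gamma_1/(200C_2)}\big\}<1 .$$

**Theorem 3.** *Let Assumptions 1 and 2 hold. For almost every $T$, the following is true for every lag $\tau\ge\tau_0$. If Assumption 3 also holds, it is true for every $\tau\ge1$.*

*Let $\rho_1\in(\rho,1)$ not be the modulus of a resonance, and let $\lambda_1,\dots,\lambda_{q_1}$ be the resonances of $T$ of modulus greater than $\rho_1$. There is $\alpha>0$ such that, for all small $h$:*

*(i) $\mathcal K_N$ has exactly $q_1$ eigenvalues of modulus at least $\rho_1^\tau$. They can be labelled so that*
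$$\lambda_{i,N}=\lambda_i^\tau+O(h^\alpha).$$

*(ii) For $f,g\in C^\infty(\mathbb T^d)$ with $g$ supported in $\mathcal M$,*
$$\langle(z-\mathcal K_N)^{-1}Pf,g\rangle=R_{f,g}(z)+O(h^\alpha),$$
*uniformly on compact subsets of $\{|z|\ge\rho_1^\tau\}\setminus\{\lambda_1^\tau,\dots,\lambda_{q_1}^\tau\}$. In particular, the spectral projection of each cluster of eigenvalues converges when tested against $f$ and $g$.*

**Proof.** Let $A=P\mathcal K^\tau$. Its range lies in $\mathcal F_N$, so its nonzero eigenvalues are those of $\mathcal K_N$, with the same multiplicities.

If $\tau\ge\tau_0$, we work in the supremum norm and set $\gamma_*=\gamma/4$. Otherwise we work in $L_2$ and set $\gamma_*=\gamma_1/2$. Since $S$ has a bounded kernel, its nonzero eigenvalues are the same on both spaces.

*Almost sure estimates.* Apply Theorem 1 or 2 with $p$ large, then Markov's inequality and the Borel–Cantelli lemma. Almost surely, for all small $h=1/n$, all $j\le4t$ and $X\in\{A,S\}$,
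$$\|X^t(A^j-S^j)X^t\|\le Ch^{\gamma_*},\qquad|\langle(A^j-S^j)f,g\rangle|\le C_{f,g}\,h^{\gamma_*}.\tag{8}$$
The second bound is obtained first for the polynomially many pairs of Fourier modes with frequencies at most $1/h$. It then extends to all smooth $f,g$ by summing their Fourier series.

Lemma 1(ii) also gives
$$\|S^t\chi_h(S)\|\le Ch^{1/2}.\tag{9}$$
In the $L_2$ case, this follows by interpolation with the trivial $L_1$ bound.

The rest of the proof is deterministic. Let $\Theta=h^{-\gamma_*/25}$. By (3) and the choice of $\rho$, the quantities $t$, $\rho^{-4\tau t}$ and $\|X^j\|$, $j\le4t$, are all $O(\Theta)$.

*No spurious eigenvalues.* Put $\varphi(w)=w^{3t}\chi_h(w)$. We have
$$\varphi(A)=A^t\big[A^t\chi_h(A)-S^t\chi_h(S)\big]A^t+A^tS^t\chi_h(S)A^t .$$
Hence (8) and (9) give $\|\varphi(X)\|\le Ch^{\gamma_*}$ for $X\in\{A,S\}$.

An eigenvalue $z$ of $A$ satisfies $|\varphi(z)|\le\|\varphi(A)\|$. If $|z|\ge\rho^\tau$, it follows that $|\chi_h(z)|\le C\Theta h^{\gamma_*}$. By Lemma 1(iii), $z$ lies within $O(h^\alpha)$ of a zero of $\chi$.

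*Resolvents.* Let $z$ range over a compact set as in (ii), and define the polynomial in $w$
$$p_z(w)=\frac{\varphi(z)-\varphi(w)}{(z-w)\varphi(z)} .$$
Its degree is less than $4t$ and its coefficients are $O(\Theta)$, so $\|p_z(X)\|=O(\Theta^3)$. Since $(z-X)p_z(X)=I-\varphi(X)/\varphi(z)$, we obtain
$$\|(z-X)^{-1}-p_z(X)\|\le C\Theta^4h^{\gamma_*},\qquad X\in\{A,S\}.\tag{10}$$
Thus one polynomial approximates both resolvents. Statement (ii) follows from (10), the second bound in (8), Lemma 1(iii) and the estimate $\|Pf-f\|_\infty=O(h)$.

*Multiplicities.* Take a small circle around $\lambda_i^\tau$. Let $\Pi_A$ and $\Pi_S$ be the corresponding Riesz projections, and set
$$\psi(w)=\frac1{2\pi\mathrm i}\oint p_z(w)\,dz .$$
By (10), $\Pi_X=\psi(X)+O(\Theta^4h^{\gamma_*})$.

For $j<3t$, the coefficient of $w^j$ in $p_z$ is $z^{-j-1}$, which is holomorphic inside the circle. So $w^{3t}$ divides $\psi$. The first bound in (8) then gives
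$$\|\psi(X)\,(\psi(A)-\psi(S))\,\psi(X)\|\le C\Theta^8h^{\gamma_*}.$$
Consequently
$$\|\Pi_A\Pi_S\Pi_A-\Pi_A\|+\|\Pi_S\Pi_A\Pi_S-\Pi_S\|\le C\Theta^{10}h^{\gamma_*}\longrightarrow0 .$$
Each projection is therefore injective on the range of the other, and their ranks agree. By Lemma 1(iii), the rank of $\Pi_S$ is the multiplicity of $\lambda_i^\tau$ as a zero of $\chi$. This proves (i). $\square$

Under Assumption 3, the $L_2$ spectrum of $\mathcal K$ is the whole unit circle. Theorem 3 says that EDMD typically approaches none of it except the point $1$. Its other leading eigenvalues converge to resonances, which are not $L_2$ eigenvalues. They thus belong to the case of vanishing weak limits that was left aside in [19].

**Example (exceptional maps exist).** Let $T$ be the cat map, with matrix $B=\begin{pmatrix}2&1\\1&1\end{pmatrix}$. Take $\tau=1$ and the indicator functions of the $n\times n$ grid. A point uniformly distributed in cell $i\in(\mathbb Z/n\mathbb Z)^2$ is sent to cell $Bi+c_1(1,0)+c_2(1,1)$, where $c_1,c_2$ are independent fair bits. Hence $\mathcal K_N$ sends the discrete character $\xi$ to the character $B\xi$, multiplied by a number of modulus
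$$|\cos(\pi\xi_1/n)\cos(\pi(\xi_1+\xi_2)/n)| .$$

In the manner of [5], we choose an arithmetically special $n$. Let $n=F_l$ be a Fibonacci number, and follow the orbit of $\xi=(F_1,F_0)$. The successive factors are $|\cos(\pi F_j/F_l)|$, two per step. Since $F_{l+j}\equiv\pm F_{l-j}\pmod{F_l}$, this sequence has period $2l$. Its product over one period is
$$\prod_{j=1}^{l-1}\cos^2(\pi F_j/F_l)\ge c>0 .$$
Indeed, for $l\ge4$ the ratio $F_{l-1}/F_l$ lies in $[3/5,2/3]$, and the other ratios are at most $2/5$ and decrease geometrically.

Thus $\mathcal K_N$ contains a weighted cyclic shift whose length tends to infinity and whose eigenvalues have modulus at least $c^{1/l}$. These eigenvalues accumulate at every point of the unit circle, although the only resonance of the cat map is $1$.

**Example (nontrivial resonances are covered).** Let $T$ be a smooth area-preserving map that is $C^1$-close to $B$ and fixes $0$, with different eigenvalues there. Let $H$ be the Hölder conjugacy close to the identity, so that $H\circ T=B\circ H$. Area is not the measure of maximal entropy of $T$. Hence $\Psi=e^{2\pi\mathrm i\,\xi\cdot H}$ has mean $c\ne0$ for some integer vector $\xi\ne0$.

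For $n=\operatorname{tr}B^l$, use lifts to define
$$T_n(x)=T(nx)/n,\qquad\phi(x)=e^{2\pi\mathrm i\,\xi\cdot H(nx)/n}.$$
The maps $T_n$ are at least as $C^1$-close to $B$ as $T$ is, so they share one value of $\rho$. For large $l$ the function $\phi$ has mean zero. The identity $B^{2l}+I=nB^l$ gives
$$\langle\phi\circ T_n^{4lj},\phi\rangle=\int\big(\mathcal L_T^{2l}\,\Psi\,\mathcal L_T^{2l}\,\bar\Psi\big)^j1\,dx .$$

Work on a space of [1] with small exponents, on which $\Psi$ is a bounded multiplier. As $l\to\infty$, the operator in parentheses tends to a rank-one operator with eigenvalue $|c|^2$. So for large $l$ the correlation decays no faster than $(|c|^2/2)^j$. The essential spectral radii of the $T_n$ on such spaces are uniformly less than one. Therefore $T_n$ has a resonance $\lambda\neq1$ with $|\lambda|\ge(|c|^2/2)^{1/(4l)}$.

For large $l$ this resonance has modulus greater than $\rho$. It persists under small perturbations of $T_n$, and Theorem 3 applies to it.

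## 7 Convergence of $\mathcal K_{N,M}$

The limits in $N$ and $M$ can be taken simultaneously. We have not tried to optimize the sample size.

**Theorem 4.** *Let $T$ and $\tau$ be as in Theorem 3, and fix a sequence $M=M(h)\ge h^{-10d}$. Suppose that either*

*(a) the $x_i$ are drawn independently from the normalized measure $\mu$; or*

*(b) Assumption 3 holds and $x_i=T^ix$, with $x$ drawn from $\mu$.*

*Then, with probability one, the conclusions of Theorem 3 hold for $\mathcal K_{N,M}$.*

**Proof.** By Assumption 2, $\|f\|_\infty\le Ch^{-d/2}\|f\|_2$ on $\mathcal F_N$. Hence $N\le Ch^{-d}$, and an orthonormal basis $(\psi_i)$ satisfies $|\psi_i|\le Ch^{-d/2}$.

The matrix of $\mathcal K_{N,M}$ is formed from the empirical means of $\psi_i\bar\psi_j$ and $(\psi_i\circ T^\tau)\bar\psi_j$. In case (a), each mean has variance at most $Ch^{-2d}/M$. In case (b), these functions have $H^{1/6}$ norm at most $Ch^{-d}$. A volume-preserving Anosov map mixes smooth observables exponentially [13], and hence also $H^{1/6}$ observables, by mollification. So the same variance bound holds.

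By Chebyshev's inequality, all $2N^2$ means are accurate to $h^{2d+1}$ outside an event of probability
$$Ch^{-8d-2}/M\le Ch^2 .$$
These probabilities are summable over $h=1/n$. Almost surely, therefore, $\|\mathcal K_{N,M}-\mathcal K_N\|=O(h)$ in both the $L_2$ and supremum norms.

The operator $\hat A=A+(\mathcal K_{N,M}-\mathcal K_N)P$ has range in $\mathcal F_N$ and restricts to $\mathcal K_{N,M}$. Since $\|\hat A-A\|=O(h)$, it satisfies (8) and the same bounds on powers as $A$. The deterministic part of the proof of Theorem 3 applies to it. $\square$

## 8 Implications for infinite-horizon predictions

The predictions in [19] converge over a fixed finite horizon. After averaging against a smooth distribution of initial conditions, the horizon can be removed.

**Corollary 1.** *In the setting of Theorem 3, suppose that $T$ is topologically mixing on its attractor, as is automatic under Assumption 3. Then, for smooth $f,g$ with $g$ supported in $\mathcal M$,*
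$$\sup_{j\ge0}\big|\langle\mathcal K_N^jPf,g\rangle-\langle f\circ T^{\tau j},g\rangle\big|=O(h^\alpha).$$
*The same holds for $\mathcal K_{N,M}$ in the setting of Theorem 4.*

**Proof.** The resonance $1$ is simple, and all other resonances lie strictly inside the unit circle [1, 13]. Choose $\rho_1\in(\rho,1)$ larger than their moduli. By Theorem 3(i), $\mathcal K_N$ has a single eigenvalue of modulus at least $\rho_1^\tau$. It equals $1$, because $\mathcal K_N1=1$.

By Cauchy's formula, each of the two correlations is the sum of a residue at $1$, independent of $j$, and an integral over $|z|=\rho_1^\tau$. The integrands are $z^j\langle(z-\mathcal K_N)^{-1}Pf,g\rangle$ and $z^jR_{f,g}(z)$, respectively. By Theorem 3(ii), the residues differ by $O(h^\alpha)$ and the integrals by $O(h^\alpha\rho_1^{\tau j})$. The argument for $\mathcal K_{N,M}$ is identical. $\square$

## 9 Conclusions

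For almost every uniformly hyperbolic system, unregularized EDMD with a local dictionary computes the leading Ruelle–Pollicott resonances. The eigenvalues, their multiplicities and their spectral projections converge in a single limit in $N$ and $M$, and no other eigenvalues approach the unit circle. For volume-preserving Anosov maps this holds for consecutive snapshots of one trajectory. The cat map shows that a genericity hypothesis is necessary.

Three restrictions remain. The radius $\rho$ given by the proof is close to one, and nothing is claimed about eigenvalues of modulus below $\rho^\tau$. Global polynomial and Fourier dictionaries do not satisfy Assumption 2. For dissipative attractors we need a lag of at least $\tau_0$ and samples from a neighborhood of the attractor. Removing these restrictions, and in particular finding the optimal radius, are natural next problems.
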